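\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,width=6in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\pb}{\boldsymbol p}

\title[Almost power Fourier decay]{Almost power Fourier decay on self-affine sets with algebraic parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Self-affine measures, Fourier decay, Salem--Zygmund theorem, Pisot and Salem numbers, Subspace Theorem}
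\subjclass[2020]{Primary 28A80, 42A38; Secondary 11J87, 11R06}

\begin{document}

\begin{abstract}
Let $\mu$ be an affinely irreducible homogeneous self-affine measure on $\R^d$ with algebraic parameters. We prove that, unless the system is of Pisot--Salem type, $\mu$ can be multiplied by a density arbitrarily close to $1$ so that its Fourier transform decays like $\exp(-(\log|\xi|)^{1-o(1)})$. For every self-similar set on the line with algebraic parameters and dimension in $(0,1)$ we deduce a dichotomy, decided by an explicit algebraic condition: either the set carries a measure with this decay, or no measure on it decays faster than a fixed power of $\log|\xi|$. For the symmetric Cantor set with algebraic ratio $\lambda$, the first case occurs exactly when $1/\lambda$ is neither a Pisot nor a Salem number.
\end{abstract}

\maketitle

\section{Introduction}

Write $e(t)=e^{2\pi it}$, and let $\widehat\nu(\xi)=\int e(\langle\xi,x\rangle)\,d\nu(x)$ be the Fourier transform of a Borel probability measure $\nu$ on $\R^d$. One calls $\nu$ \emph{Rajchman} if $\widehat\nu$ vanishes at infinity, and one speaks of \emph{power Fourier decay} if $\widehat\nu(\xi)=O(|\xi|^{-c})$ for some $c>0$. This paper asks how fast $\widehat\nu$ can decay when $\nu$ is carried by a given self-affine set.

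A \emph{homogeneous affine iterated function system} (IFS) is a family
\[
\Phi=\{\phi_\ell(x)=Ax+a_\ell\}_{\ell=1}^m,
\]
where $A\in GL_d(\R)$ has spectral radius less than $1$ and $a_\ell\in\R^d$. Its \emph{attractor} $K$ is the set of all sums $\sum_{n\ge0}A^na_{\omega_n}$ with $\omega_n\in\{1,\dots,m\}$. If the digits $\omega_n$ are independent with law $\pb=(p_\ell)_{\ell=1}^m$, the law $\mu$ of this sum is the \emph{self-affine measure} of $\Phi$ and $\pb$. The system is \emph{affinely irreducible} if no affine hyperplane contains $K$. The basic example is $\{\lambda x,\lambda x+1\}$. Its self-affine measures are the Bernoulli convolutions, and for $0<\lambda<1/2$ its attractor is the symmetric Cantor set $C_\lambda$.

\subsection{Background}

An algebraic integer $\beta>1$ is a \emph{Pisot number} if its other conjugates lie in the open unit disc. It is a \emph{Salem number} if they lie in the closed unit disc and one of them has modulus $1$. By the work of Erd\H{o}s \cite{Er39}, Salem \cite{Sa43}, and Salem and Zygmund \cite{SZ55}, the set $C_\lambda$ carries a Rajchman measure exactly when $1/\lambda$ is not a Pisot number. This qualitative theory was extended to self-similar systems by Li and Sahlsten \cite{LS22}, Br\'emont \cite{Br21}, Varj\'u and Yu \cite{VY22} and Rapaport \cite{Ra22}. Recently Feng and Yi \cite{FY26} determined all non-Rajchman homogeneous self-affine measures.

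Much less is known about rates. By an argument of Erd\H{o}s \cite{Er40} and Kahane \cite{Ka71}, developed further by Solomyak \cite{So21,So22}, power decay holds for almost every contraction parameter. The argument says nothing about any given parameter, and characterizing power decay is an open problem even on the line \cite{Va21}. The explicit homogeneous examples in \cite{DFW07,FY26,St} are absolutely continuous, and their decay comes from exact zeros of the Fourier transform.

For other algebraic parameters, Kershner \cite{Ke36}, Bufetov and Solomyak \cite{BS14}, and Varj\'u and Yu \cite{VY22} obtained bounds of the form $O((\log|\xi|)^{-c})$. The difficulty is arithmetic. Power decay of the natural measure on $C_{2/5}$ would imply that a positive proportion of the numbers $(5/2)^n$ stay a fixed distance from the integers, which is not known. The absolute continuity of algebraic Bernoulli convolutions is now largely understood; see Cheng, Fang, Ma and Zhang \cite{CFMZ26} and the references there. Yet we know of no earlier bound $O(\exp(-(\log|\xi|)^{c}))$, for any $c>0$, for any probability measure on $C_{2/5}$.

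\subsection{Statement of the main results}

We compare the following two types of behaviour.

\begin{defn}
A probability measure $\nu$ has \emph{almost power Fourier decay} if for every $\eta\in(0,1)$,
\[
\widehat\nu(\xi)=O\bigl(\exp(-(\log|\xi|)^{1-\eta})\bigr)\qquad\text{as }|\xi|\to\infty.
\]
A compact set $K$ \emph{allows only logarithmic decay} if there is $C>0$ such that $\limsup_{|\xi|\to\infty}(\log|\xi|)^C|\widehat\nu(\xi)|>0$ for every probability measure $\nu$ on $K$.
\end{defn}

The next definition is modelled on the generalized Pisot IFSs of \cite{FY26}. The difference is that conjugates on the unit circle are permitted. The pairing $\langle\cdot,\cdot\rangle$ is extended bilinearly to $\C^d$.

\begin{defn}\label{d-PS}
A \emph{Pisot--Salem tuple} is a nonempty set $\{\beta_1,\dots,\beta_k\}$ consisting of all the conjugates of modulus greater than $1$ of some algebraic integer. We call $\Phi$ a \emph{Pisot--Salem IFS} if there are such a tuple, vectors $\zeta_j\in\C^d\setminus\{0\}$ and polynomials $P_\ell\in\Z[x]$ with
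\[
A^\top\zeta_j=\beta_j^{-1}\zeta_j,\qquad \langle\zeta_j,a_\ell-a_1\rangle=P_\ell(\beta_j)\qquad(1\le j\le k,\ 1\le\ell\le m).
\]
\end{defn}

Our main result needs no separation condition, and $A$ need not be diagonalizable.

\begin{thm}\label{t-main}
Let $\mu$ be the self-affine measure of an affinely irreducible IFS $\Phi=\{Ax+a_\ell\}_{\ell=1}^m$ on $\R^d$ and a strictly positive probability vector. Assume one of the following.
\begin{itemize}
\item[(a)] The entries of $A$ and of the $a_\ell$ are algebraic, and $\Phi$ is not a Pisot--Salem IFS.
\item[(b)] The eigenvalues of $A$ are algebraic, and the spectrum of $A^{-1}$ contains no Pisot--Salem tuple.
\end{itemize}
Then for every $\varepsilon\in(0,1)$ there is a probability measure $\nu$ with almost power Fourier decay such that
\[
(1-\varepsilon)\mu\le\nu\le(1+\varepsilon)\mu.
\]
\end{thm}

The excluded systems behave very differently.

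\begin{thm}\label{t-conv}
Let $\Phi$ be an affinely irreducible Pisot--Salem IFS with attractor $K$, and let $\pi(x)=(\langle\zeta_1,x\rangle,\dots,\langle\zeta_k,x\rangle)$. If $\pi(K)$ has upper box dimension less than $k$, then $K$ allows only logarithmic decay.
\end{thm}

On the line we obtain a complete classification, without assuming homogeneity. It is a quantitative form of the Salem--Zygmund theorem. Every IFS on $\R$ whose attractor is not a point can be normalized as below by an affine conjugation and a relabelling.

\begin{thm}\label{t-line}
Let $\{\phi_\ell(x)=r_\ell x+a_\ell\}_{\ell=1}^m$ be an IFS on $\R$ with algebraic coefficients, $0<|r_\ell|<1$, $\phi_1(0)=0$ and $\phi_2(1)=1$. Suppose that its attractor $K$ has Hausdorff dimension less than $1$. Let $F\subset\R$ be the field generated by the coefficients.
\begin{itemize}
\item[(i)] Suppose that every $r_\ell^{-1}$ is an algebraic integer, and that $|\sigma(r_\ell^{-1})|\le1$ for every $\ell$ and every embedding $\sigma\colon F\to\C$ other than the inclusion. Then $K$ allows only logarithmic decay.
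\item[(ii)] In all other cases $K$ carries a measure with almost power Fourier decay.
\end{itemize}
In particular, for algebraic $\lambda\in(0,1/2)$, the set $C_\lambda$ carries a measure with almost power Fourier decay if and only if $1/\lambda$ is neither a Pisot nor a Salem number.
\end{thm}

Since $\nu$ and $\mu$ have the same null sets, Theorem~\ref{t-main} also gives information on $\mu$-typical points. Here is one instance.

\begin{cor}\label{c-disc}
Let $\mu$ be as in Theorem~\ref{t-main}, and let $q_1,q_2,\ldots\in\R^d$ have mutual distances at least $1$. Then for $\mu$-a.e.\ $x$ and every $\eta\in(0,1)$, the discrepancy modulo $1$ of $(\langle q_n,x\rangle)_{n\le N}$ is $O(\exp(-(\log N)^{1-\eta}))$.
\end{cor}

We do not reach power decay, so we leave open whether $C_{2/5}$ has positive Fourier dimension. Nor do we prove almost power decay for $\mu$ itself. The implied constants are ineffective.

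\subsection{About the proofs}

Power decay is proved in \cite{DFW07,FY26} through an alternative: each stretch of the infinite product for $\widehat\mu(\xi)$ either has phases far from the integers, or forces a factor close to an exact zero. In our setting such zeros need not exist, so we create them. We build the measure one block of digits at a time, and after each block we subtract characters so as to cancel the Fourier transform at the frequencies that have not yet decayed enough. These corrections disturb one another, and the scheme works only if there are very few such frequencies.

To count them, we round the phases of a frequency to integers and call an index a \emph{defect} if the rounded sequence violates the linear recurrence satisfied by the phases. Among $N$ indices, the Erd\H{o}s--Kahane argument allows $\exp(O(T\log(N/T)))$ patterns with $T$ defects, while $T$ defects guarantee a gain of only $e^{-cT}$. Proposition~\ref{p-count} replaces this count by $e^{o(T)}$, provided that frequencies differing only in the first $TN^\eta$ indices are identified.

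Two steps in its proof have close counterparts in \cite{CFMZ26}, where defects are counted in the study of $L^r$ densities. One is to confine all free choices to $O(T)$ indices, and the other is to add randomly shifted copies. We combine them with a Whitney decomposition, which finds windows in which nearly all defects lie in boundedly many intervals of small total length. The Subspace Theorem, in a form due to Evertse \cite{Ev84}, shows that such intervals can never contain all the defects.

Theorem~\ref{t-conv} is much easier. Its proof is a quantitative version of the lattice point argument of \cite{SZ55,VY22}.

\subsection{Organization of the paper}
Section~\ref{s-2} fixes notation. Section~\ref{s-3} contains the Diophantine input and Section~\ref{s-4} the counting estimate. Theorem~\ref{t-main} is proved in Section~\ref{s-5}, and the remaining results in Section~\ref{s-6}. Section~\ref{s-7} gives examples.

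\section{Preliminaries}\label{s-2}

\subsection{Notation}
In Sections~\ref{s-2}--\ref{s-5} we assume the hypotheses of Theorem~\ref{t-main}. After a translation, $a_1=0$. The letter $C$ denotes positive constants depending only on $\Phi$ and $\pb$, which may change from line to line. Intervals of indices are understood to be intersected with $\Z$.

Put $B=A^\top$. Fix a norm $\|\cdot\|$ on $\C^d$ with $\rho:=\|B\|<1$, and put $\Lambda=\|B^{-1}\|$. On all other spaces we use the Euclidean norm. Define
\[
\tau(\xi)=\max\{n\in\Z:\|B^n\xi\|\ge1\},\qquad \tau(0)=-\infty.
\]
Then $\tau(B^n\xi)=\tau(\xi)-n$, and $1\le\|B^{\tau(\xi)}\xi\|<\Lambda$ for $\xi\ne0$. Moreover $\tau(\xi\pm\xi')\le\max\{\tau(\xi),\tau(\xi')\}+C$, and $\tau(\xi)$ is comparable to $\log|\xi|$ for large $|\xi|$.

The \emph{phases} of $\xi\in\C^d$ are the vectors
\[
x_n(\xi)=\bigl(\langle B^n\xi,a_\ell\rangle\bigr)_{\ell=1}^m,\qquad n\in\Z.
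\]
Let $\|\cdot\|_{\Z^m}$ be the distance to $\Z^m$. For real $\xi$ and an interval $I$, put
\[
\psi_I(\xi)=\sum_{n\in I}\|x_n(\xi)\|_{\Z^m}^2 .
\]
Note that $\psi_I(\xi\pm\xi')\le2\psi_I(\xi)+2\psi_I(\xi')$, and that $\psi_{[n,\infty)}(\xi)\le C$ if $\tau(\xi)<n$.

By the Cayley--Hamilton theorem there is $P(x)=\sum_{i=0}^qc_ix^i\in\Z[x]$, with $c_0c_q\ne0$ and $P(A)=0$, each of whose roots is conjugate to an eigenvalue of $A$. For a sequence $z=(z_n)$ in $\C^m$, write
\[
(\partial z)_n=\sum_{i=0}^qc_iz_{n+i},\qquad z[n]=(z_n,\dots,z_{n+q-1})\in\C^{mq}.
\]
Thus $\partial x(\xi)=0$. By irreducibility the vectors $A^ia_\ell$ with $0\le i<q$ span $\R^d$, so the map $\zeta\mapsto x(\zeta)[0]$ is injective on $\C^d$.

A \emph{defect} of a sequence $z$ in $\Z^m$ is an index $n$ with $(\partial z)_n\ne0$. For $\xi\in\R^d$, let $z_n(\xi)$ be a point of $\Z^m$ nearest to $x_n(\xi)$. By the \emph{defects of $\xi$} we mean those of $z(\xi)$. Since $\partial z(\xi)=\partial(z(\xi)-x(\xi))$, the vectors $(\partial z(\xi))_n$ lie in a fixed finite set, and
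\begin{equation}\label{e-def}
\xi\text{ has at most }C\psi_{[a,b+q]}(\xi)\text{ defects in }[a,b].
\end{equation}

\subsection{Two simple facts}
Let $H(\xi)=\sum_\ell p_\ell\,e(\langle\xi,a_\ell\rangle)$, so that $\widehat\mu(\xi)=\prod_{n\ge0}H(B^n\xi)$.

\begin{lem}\label{l-prod}
There is $\kappa>0$ such that for $\xi\in\R^d$, every interval $I\subset[a,\infty)$, and every $\zeta\in\C^d$ with $\|B^a\zeta\|\le1$,
\[
\prod_{n\in I}|H(B^n(\xi+\zeta))|\le Ce^{-\kappa\psi_I(\xi)}.
\]
\end{lem}

\begin{proof}
Since $a_1=0$, we have $|H(\xi)|^2\le1-p_1\sum_\ell p_\ell(1-\cos2\pi\langle\xi,a_\ell\rangle)$. Hence $|H(B^n\xi)|\le\exp(-\kappa\|x_n(\xi)\|_{\Z^m}^2)$ for some $\kappa>0$. This upper bound is bounded away from $0$, and adding $\zeta$ changes the $n$-th factor by at most $C\rho^{n-a}$. It remains to note that $\prod_{i\ge0}(1+C\rho^i)<\infty$.
\end{proof}

\begin{lem}\label{l-col}
For each $n\in\Z$ there is a colouring $\chi_n$ of $\R^d$ with at most $C$ colours such that, on each colour class, $\tau(\xi-\xi')$ never equals $n$, and $\tau(\xi-\xi')<n$ is an equivalence relation.
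\end{lem}

\begin{proof}
Partition $\R^d$ into congruent cubes of diameter less than $1$. Colour them periodically so that distinct cubes of the same colour are at distance at least $2+\Lambda$. Give $\xi$ the colour of the cube containing $B^n\xi$.
\end{proof}

\section{A consequence of the Subspace Theorem}\label{s-3}

We use the following result; see also \cite[Proposition~6.2.1]{EG15}. Absolute values are normalized so that the product formula holds.

\begin{thm}[{\cite[Theorem~2]{Ev84}}]\label{t-Ev}
Let $F$ be a number field and $\cS$ a finite set of places containing the archimedean ones. Let $v\in\cS$, $s\in\N$ and $\varepsilon>0$. There is $c>0$ such that for all $\cS$-integers $y_1,\dots,y_s\in F$ with no vanishing nonempty subsum,
\[
|y_1+\dots+y_s|_v\prod_{j=1}^s\prod_{w\in\cS}|y_j|_w\ \ge\ c\,\max_j|y_j|_v\,\Bigl(\prod_{w\in\cS}\max\{1,|y_1|_w,\dots,|y_s|_w\}\Bigr)^{-\varepsilon}.
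\]
\end{thm}

The hypotheses (a) and (b) enter through the next proposition. It is essential that $\alpha$ does not depend on $R$.

\begin{prop}\label{p-D}
There is $\alpha\in(0,1)$ such that the following holds for every $R\in\N$ and all sufficiently large $M\in\N$. Let $\xi\in\R^d\setminus\{0\}$, and let $z\colon\Z\to\Z^m$ satisfy $\|z_n-x_n(\xi)\|\le M$ for all $n$. Then the defects of $z$ in $[\tau(\xi)-M,\tau(\xi)]$ cannot be covered by $R$ intervals containing at most $\alpha M$ integers in total.
\end{prop}

\begin{proof}
Suppose that such a cover exists. The constants $C$ below depend on neither $R$ nor $\alpha$. After shifting indices, $\tau(\xi)=M$. Adding the point $M$ to the cover, we get disjoint nonempty integer intervals $J_1,\dots,J_s\subset[0,M]$, with $s\le R+1$, $M\in J_1$ and $\sum_j\#J_j\le\alpha M+1$. Put $n_j=\min J_j$.

\emph{Step 1: a short expansion of $z[n]$.}
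Let $S$ be the rational companion matrix such that $y[n]=Sy[n+1]$ whenever $(\partial y)_n=0$. Its eigenvalues are the reciprocals of the roots of $P$. Put
\[
b_1=z[n_1],\qquad b_j=z[n_j]-S^{\#J_j}z[n_j+\#J_j]\quad(j\ge2).
\]
Comparing $z$ with $x(\xi)$, and using $\|x(\xi)[M+1]\|\le C$ when $j=1$, we get $\|b_j\|\le MC^{\#J_j}$. The vector $c_0^{\#J_j}b_j$ is integral. If $n=0$, or if $n\in[0,M]$ lies in no $J_j$, then
\begin{equation}\label{e-exp}
S^nz[n]=\sum_{j:\,n_j\ge n}S^{n_j}b_j .
\end{equation}

\emph{Step 2: linear forms.}
Let $E_\beta$ denote the generalized eigenspaces of $S$. In case (a), let $V=\{x(\zeta)[0]:\zeta\in\C^d\}$. In case (b), let $V$ be the sum of the $E_\beta$ over the eigenvalues $\beta$ of $A^{-1}$. Since $Sx(\zeta)[0]=x(B^{-1}\zeta)[0]$, in both cases $V$ is $S$-invariant and contains $x(\xi)[0]$. Also $V$ is defined over a number field $F\subset\C$, which we take to contain the eigenvalues of $S$.

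We fix a finite list of triples $(\beta,v,\lambda)$. In each, $\beta$ is an eigenvalue of $S$, $v$ is a place of $F$ with $|\beta|_v>1$, and $\lambda$ is a linear form with coefficients in the ring of integers of $F$ that vanishes on $E_{\beta'}$ for all $\beta'\ne\beta$.
\begin{itemize}
\item For each $\beta$ with $|\beta|>1$, let $v$ be the place given by $F\subset\C$, and let $\lambda$ run through a basis of those forms of this kind that vanish on $V$.
\item For each $\beta$ that is not an algebraic integer, let $v$ be a finite place with $|\beta|_v>1$, and let $\lambda$ run through a basis of all forms of this kind.
\end{itemize}
The vector $z[0]$ is integral and lies within $CM$ of $V$. So for every triple,
\begin{equation}\label{e-small}
|\lambda(z[0])|_v\le M^C.
\end{equation}

\emph{Step 3: a nonzero rational vector annihilated by all the forms.}
Let $\cS$ consist of the archimedean places and the places dividing $c_0c_q$. Fix a triple, and put $y_j=\lambda(S^{n_j}b_j)$. Then $y_j=\beta^{n_j}\gamma_j$, where
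\[
\gamma_j=\sum_{i<mq}\binom{n_j}{i}\beta^{-i}\lambda\bigl((S-\beta)^ib_j\bigr).
\]
Here $\beta$ is an $\cS$-unit, and $\gamma_j$ is an $\cS$-integer with $\log|\gamma_j|_w\le C(\#J_j+\log M)$ for $w\in\cS$.

Put $\varepsilon=\alpha/(R+1)$ and $\ell_j=\#J_j+\varepsilon M$. For large $M$ we have $\sum_j\ell_j\le3\alpha M$. If $\gamma_j\ne0$, the product formula gives $\bigl|\log|\gamma_j|_w\bigr|\le C\ell_j$ for all $w\in\cS$. Hence Theorem~\ref{t-Ev} shows that for large $M$, whenever $I\ne\emptyset$ and $(y_j)_{j\in I}$ has no vanishing nonempty subsum,
\begin{equation}\label{e-Ev}
\log\Bigl|\sum_{j\in I}y_j\Bigr|_v\ge\Bigl(\max_{j\in I}n_j\Bigr)\log|\beta|_v-C\sum_{j\in I}\ell_j .
\end{equation}

Partition $\{1,\dots,s\}$ into minimal nonempty sets $I_1,I_2,\dots$ over which the $y_j$ sum to zero, and a remainder $I_0$ with no vanishing nonempty subsum. If $I_0\ne\emptyset$, then \eqref{e-exp}, \eqref{e-small} and \eqref{e-Ev} give $\max_{I_0}n_j\le C\sum_{I_0}\ell_j$. For $i\ge1$ we have
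\[
\max_{I_i}n_j-\min_{I_i}n_j\le C\sum_{j\in I_i}\ell_j .
\]
This is trivial if $I_i$ is a singleton. Otherwise it follows from \eqref{e-Ev}, applied to $I_i$ with the index of smallest $n_j$ removed.

Take the union of the $J_j$ and, over all triples, of the intervals $[0,\max_{I_0}n_j]$ and $[\min_{I_i}n_j,\max_{I_i}n_j]$. It contains at most $C\alpha M$ integers. We fix $\alpha$ so small that it misses some integer $n\in[0,M/2]$. For every triple, the set $\{j:n_j\ge n\}$ is then a union of sets $I_i$ with $i\ge1$. By \eqref{e-exp}, all our forms vanish at the rational vector $u=S^nz[n]$. Moreover $u\ne0$, because $\|x(\xi)[n]\|\ge C^{-1}\rho^{-M/2}$.

\emph{Step 4: the contradiction.}
Let $u_\beta\in E_\beta$ be the components of $u$. We have shown that $u_\beta=0$ unless $\beta$ is an algebraic integer, and that $u_\beta\in V$ if $|\beta|>1$. These properties persist when a rational polynomial in $S$ is applied to $u$. So we may assume that $u\neq0$ and $g(S)u=0$ for an irreducible $g\in\Q[x]$.

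The components of $u$ at the roots of $g$ are then eigenvectors, and they are permuted transitively by the Galois group. After multiplying $u$ by a positive integer, there are $P_\ell\in\Z[x]$ such that the first $m$ coordinates of $u_\beta$ are $P_1(\beta),\dots,P_m(\beta)$ for every root $\beta$ of $g$. These roots are algebraic integers, and by the choice of $P$ some of them have modulus greater than $1$. Those that do form a Pisot--Salem tuple $\{\beta_1,\dots,\beta_k\}$.

Since $0\ne u_{\beta_j}\in V$, each $\beta_j$ is an eigenvalue of $A^{-1}$, which contradicts (b). In case (a), $u_{\beta_j}=x(\zeta_j)[0]$ for some $\zeta_j\ne0$. Then $B\zeta_j=\beta_j^{-1}\zeta_j$ and $\langle\zeta_j,a_\ell\rangle=P_\ell(\beta_j)$. So $\Phi$ is a Pisot--Salem IFS, which is again a contradiction.
\end{proof}

\begin{cor}\label{c-log}
For every $W>0$ there is $M_W$ such that the following holds for integers $M\ge M_W$ and all $\xi\in\R^d\setminus\{0\}$. Every $z\colon\Z\to\Z^m$ with $\sup_n\|z_n-x_n(\xi)\|\le\sqrt m$ has at least $W\log M$ defects in $[\tau(\xi)-M,\tau(\xi)]$. Moreover,
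\[
\psi_{[\tau(\xi)-M,\infty)}(\xi)\ge W\log M .
\]
\end{cor}

\begin{proof}
Let $b=\lceil4/\alpha\rceil$ and $t=\tau(\xi)$, and fix $R$. For large $i$, the interval $[t-b^{i+1},t-b^i)$ contains more than $R$ defects. Otherwise $[t-b^i,t]$ and $R$ single points would form a cover forbidden by Proposition~\ref{p-D}. Summing over $i$ proves the first assertion, since $R$ is arbitrary. The second follows from \eqref{e-def}.
\end{proof}

\section{Counting frequencies with few defects}\label{s-4}

This section is devoted to the following estimate.

\begin{prop}\label{p-count}
Let $\delta,\eta\in(0,1)$, let $N$ be sufficiently large, and let $T\ge\log N$. Suppose that $\cX\subset\R^d$ has these properties:
\begin{itemize}
\item[(i)] every $\xi\in\cX$ satisfies $\tau(\xi)\le N$ and has at most $T$ defects in $[0,\infty)$;
\item[(ii)] $\tau(\xi-\xi')\ge TN^\eta$ for all distinct $\xi,\xi'\in\cX$.
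\end{itemize}
Then $\#\cX\le e^{\delta T}$.
\end{prop}

We fix such a set $\cX$, which is finite because it is bounded and separated. We may assume that $TN^\eta\le2N$, since otherwise $\#\cX\le1$. Let $D(\xi)\subset[0,2N]$ be the set of nonnegative defects of $\xi\in\cX$. Let $W\ge2$ be a constant, to be chosen at the end in terms of $\delta$. Throughout, $N$ is large in terms of $W$ and $\eta$.

\subsection{Where two frequencies can separate}
Fix an integer $\ell_0\ge\max\{M_{3W},2W\}$.

\begin{lem}\label{l-loc}
The set $\cX$ can be split into at most $4W\ell_0e^{4T/W}$ classes, each with a set $E\subset\Z$ such that for distinct $\xi,\xi'$ in the class, $\tau(\xi-\xi')\in E$, and $D(\xi)$ meets $[n-\ell_0,n)$ for every $n\in E$.
\end{lem}

\begin{proof}
Given $\xi$, we scan the integers upwards from $n=\ell_0$. If $D(\xi)$ meets $[n-\ell_0,n)$, we put $n$ into $E$ and pass to $n+1$. Otherwise let $\ell\ge1$ be the least integer such that $[n,n+\ell)$ contains at least $W\log(\ell+\ell_0)$ defects. We call $[n,n+\ell)$ a \emph{run} and pass to $n+\ell$. If there is no such $\ell$, then $[n,\infty)$ is the last run. We classify the points of $\cX$ by their runs.

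The runs are determined by the lengths $\ell_1,\dots,\ell_p$ of the finite runs and the lengths $e_0,\dots,e_p\ge0$ of the stretches of $E$ preceding the $p+1$ runs. We have $\sum_{i\ge1}\log(\ell_i+\ell_0)\le T/W$ and $\sum_ie_i\le\ell_0T$. So the weight
\[
\prod_{i=1}^p(\ell_i+\ell_0)^{-3}\prod_{i=0}^pe^{-e_i/(W\ell_0)}
\]
is at least $e^{-4T/W}$. The sum of this weight over all finite sequences is at most $2W\ell_0\sum_{p\ge0}(W/\ell_0)^p\le4W\ell_0$. This bounds the number of classes.

Suppose that $\xi,\xi'$ are in the same class and that $t=\tau(\xi-\xi')$ lies in a run starting at $n$. Put $M=t-n+\ell_0$. Each of $\xi,\xi'$ has fewer than $W\log M+1$ defects in $[t-M,t]$. So $z(\xi)-z(\xi')$ has fewer than $3W\log M$ defects there, contrary to Corollary~\ref{c-log}. As $t\ge TN^\eta\ge\ell_0$, we conclude that $t\in E$.
\end{proof}

\subsection{Windows in which the defects are concentrated}
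For a dyadic interval $I$, let $I^*$ be the concentric interval of length $5|I|$. Put $M_*=N^{\eta/4}/24$.

\begin{lem}\label{l-cov}
For every $R_0$ there is $R_1=R_1(R_0,W,\eta)$ such that the following holds for large $N$. Let $D\subset\Z$ with $\#D\le T$. Then there are a power of two $R\in[R_0,R_1]$, a family of disjoint dyadic intervals $I$, and subsets $I'\subset I^*$, with these properties:
\begin{itemize}
\item[(i)] $M_*\le|I|\le TN^{\eta/2}$, every point within $M_*$ of $D$ lies in some $I$, and no point lies in more than ten of the $I^*$;
\item[(ii)] $t_I:=\#(D\cap I^*)\le25N^{-\eta/4}|I|$;
\item[(iii)] $I'$ is a union of at most $\alpha R/2$ dyadic intervals of length $|I|/R$;
\item[(iv)] the numbers $t_I':=\#(D\cap I^*\setminus I')$ satisfy $\sum_It_I'\le T/(W\log R)$.
\end{itemize}
\end{lem}

\begin{proof}
For $u>0$, let $\Omega_u$ be the union of the open intervals $J\subset\R$ with $\#(D\cap J)>u|J|$. Put $r_u(x)=\operatorname{dist}(x,\R\setminus\Omega_u)$, which is nonincreasing in $u$. The weak type inequality gives $|\Omega_u|\le2T/u$, so $r_u\le T/u$. Also $r_u\ge1/u$ on $D$.

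Let $b=384/\alpha$, and consider the levels $u=b^iN^{-\eta/2}$, $i\ge0$, with $bu\le N^{-\eta/4}$. For each $y\in D$, the sum of $L_u(y):=\log_2(r_u(y)/r_{bu}(y))\ge0$ over these levels telescopes, and it is at most $2\log_2N$. There are at least $\eta\log N/(8\log b)$ levels. So we can fix one with $\sum_{y\in D}L_u(y)\le C_\eta T$, where $C_\eta$ does not depend on $N$. Then
\[
\sum_{j\ge0}2^j\,\#\{y\in D:L_u(y)\ge2^j\}\le2C_\eta T .
\]
Among any $\lceil20C_\eta W\rceil$ consecutive terms, one is at most $T/(10W)$. Taking $R=2^{2^j}$ for such a term, we obtain $R\in[R_0,R_1]$ with
\begin{equation}\label{e-poor}
\#\{y\in D:r_{bu}(y)\le r_u(y)/R\}\le\frac{T}{10W\log R}.
\end{equation}

The maximal dyadic intervals $I$ on which $r_u\ge10|I|$ partition $\Omega_u$. Maximality gives $r_u\le22|I|$ on $I$, and it gives a point $x_I\notin\Omega_u$ within $24|I|$ of every point of $I^*$. Thus $8|I|\le r_u\le24|I|$ on $I^*$, which bounds the overlap of the $I^*$ by ten. We keep the intervals with $|I|\ge M_*$. A point within $M_*$ of $D$ has $r_u\ge23M_*$, so it lies in one of them. This proves (i). An open interval of length $25|I|$ contains both $I^*$ and $x_I$, which proves (ii).

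Suppose that an open interval $J$ with $\#(D\cap J)>bu|J|$ meets $I^*$. Then $|J|<24|I|$, since otherwise an interval of length $3|J|$ would show that $x_I\in\Omega_u$. So $J$ lies in $(x_I-48|I|,x_I+48|I|)$, which contains at most $96u|I|$ points of $D$. The weak type inequality now gives
\[
|\Omega_{bu}\cap I^*|\le192|I|/b=\alpha|I|/2 .
\]
Let $I'$ be the union of the dyadic intervals of length $|I|/R$ contained in $\Omega_{bu}\cap I^*$. Then (iii) holds. Every $y\in D\cap I^*\setminus I'$ has $r_{bu}(y)\le|I|/R$, so it is counted in \eqref{e-poor}. This proves (iv).
\end{proof}

We apply Lemma~\ref{l-cov} to each $D(\xi)$, with $R_0=C_0W^2\ell_0^2$, where $C_0\ge4$ is large in terms of $\Phi$. Call $I$ \emph{heavy} if $t_I\ge W\log N$. There are at most $10T/(W\log N)$ heavy intervals.

We refine the classes of Lemma~\ref{l-loc} by recording $R$ and, for every heavy $I$, the data $I,I',t_I,t_I'$ and $\chi_{\min I}(\xi)$. For one interval these data take at most $N^5$ values. Hence
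\begin{equation}\label{e-classes}
\text{the number of refined classes is at most }4W\ell_0R_1e^{64T/W}.
\end{equation}

If $\xi\ne\xi'$ lie in the same refined class, then $t=\tau(\xi-\xi')$ lies in one of their common heavy intervals. Indeed, Corollary~\ref{c-log} applied to $z(\xi)-z(\xi')$ shows that one of $\xi,\xi'$ has at least $W\log N$ defects in $[t-M_*,t]\subset[0,\infty)$, and we then use (i).

\subsection{Counting inside one window}

\begin{lem}\label{l-win}
Let $I$ be a heavy interval of a refined class. Let $\cY$ be a nonempty subset of the class such that $\tau(\xi-\xi')\in I$ for all distinct $\xi,\xi'\in\cY$. Then
\[
\log\#\cY\le Ct_I/W+2t_I'\log R .
\]
\end{lem}

\begin{proof}
We may assume that $\#\cY\ge2$. Then $I$ meets $[TN^\eta,\infty)$, so $I^*\subset[0,\infty)$. Write $t=t_I$, $t'=t_I'$ and $r=|I|/R$. By Lemma~\ref{l-loc}, $\#(E\cap I)\le\ell_0t$. Fix $g\in\N$ with $\sum_{i\ge g}\rho^{i-1}\le1/2$, and put
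\[
h=\Bigl\lfloor\frac{r}{2gW\ell_0^2\,t}\Bigr\rfloor .
\]
By Lemma~\ref{l-cov}(ii) the fraction is large, so $h\ge r/(4gW\ell_0^2t)$.

Choose integers $s_1,\dots,s_h\in[0,r)$. Call a pair $(j,n)$ with $n\in E\cap I$ \emph{crowded} if $|n+s_j-n'-s_{j'}|<g$ for some $j'\ne j$ and $n'\in E\cap I$. For independent uniform $s_j$, the expected number of crowded pairs is at most $2gh^2(\ell_0t)^2/r\le ht/W$. We fix shifts with at most $ht/W$ crowded pairs.

To a tuple $(\xi_1,\dots,\xi_h)\in\cY^h$ we attach a code with two parts:
\begin{itemize}
\item the colour $\chi_n(\xi_j)$ for each crowded pair $(j,n)$;
\item the multiset of the $ht'$ pairs $\bigl(n+s_j,(\partial z(\xi_j))_n\bigr)$, where $1\le j\le h$ and $n\in D(\xi_j)\cap I^*\setminus I'$.
\end{itemize}
We claim that the code determines the tuple.

Suppose that two distinct tuples $(\xi_j)$ and $(\xi_j')$ have the same code. Put $\zeta_j=B^{-s_j}(\xi_j-\xi_j')$ and $\zeta=\sum_j\zeta_j$. If $\zeta_j\ne0$, then $\tau(\xi_j-\xi_j')\in E\cap I$, and by Lemma~\ref{l-col} the pair $(j,\tau(\xi_j-\xi_j'))$ is not crowded. So the finite values among the $\tau(\zeta_j)$ are at least $g$ apart. If $n_*$ is the largest, the choice of $g$ gives $1/2\le\|B^{n_*}\zeta\|\le\Lambda+1/2$. Hence $\zeta\ne0$, and $\tau(\zeta)$ lies within $r+C$ of $I$.

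The integer sequence
\[
z_n=\sum_{j=1}^h\bigl(z_{n-s_j}(\xi_j)-z_{n-s_j}(\xi_j')\bigr)
\]
satisfies $\|z_n-x_n(\zeta)\|\le h\sqrt m\le|I|$. For $n\in[\tau(\zeta)-|I|,\tau(\zeta)]$, all the indices $n-s_j$ lie in $I^*$. The contributions to $(\partial z)_n$ from defects outside $I'$ cancel, because the two multisets agree. So the defects of $z$ in this window lie in $I'+[0,r)$. That set is covered by at most $R_1$ intervals with at most $\alpha|I|$ integers in total. Since $|I|\ge M_*$ is large, this contradicts Proposition~\ref{p-D}. The claim follows.

The elements of the multiset come from a set of size at most $C|I|$, and $|I|/h\le CW\ell_0^2Rt$. Using $\binom{a+b}{b}\le(e+ea/b)^b$ to count multisets, we obtain
\[
h\log\#\cY\le Cht/W+ht'\log\bigl(CW\ell_0^2R\,t/t'\bigr),
\]
where the last term is absent if $t'=0$. Finally, $t'\log(t/t')\le t/W+t'\log W$, and $CW^2\ell_0^2\le R_0\le R$.
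\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-count}]
Fix a refined class, and list its heavy intervals $I_1,I_2,\dots$ from right to left. By Lemma~\ref{l-col}, $\tau(\xi-\xi')<\min I_1$ is an equivalence relation on the class. A set of representatives satisfies the hypothesis of Lemma~\ref{l-win} for $I_1$. Inside each equivalence class we repeat the argument with $I_2$, and so on. After the last interval only singletons remain. By Lemma~\ref{l-cov}(i) and (iv), the logarithm of the size of the refined class is therefore at most
\[
\sum_{I\text{ heavy}}\bigl(Ct_I/W+2t_I'\log R\bigr)\le CT/W .
\]
With \eqref{e-classes}, this gives $\#\cX\le4W\ell_0R_1e^{CT/W}$. Choose $W\ge2C/\delta$. Since $T\ge\log N$, the right side is at most $e^{\delta T}$ for large $N$.
\end{proof}

\section{Proof of Theorem \ref{t-main}}\label{s-5}

Let $\E$ denote expectation over independent digits $\omega_n$ with law $\pb$. We first treat one range of frequencies.

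\begin{prop}\label{p-one}
Let $\eta\in(0,1/2)$. For every sufficiently large $N$ there is a real function $f$ of $\omega_0,\dots,\omega_{7N-1}$, with $\E f=1$ and $|f-1|\le1/N$, such that
\[
\Bigl|\E\Bigl[f\cdot e\Bigl(\Bigl\langle\xi,\sum_{n=0}^{7N-1}A^na_{\omega_n}\Bigr\rangle\Bigr)\Bigr]\Bigr|\le\exp(-N^{1-2\eta})
\]
for all $\xi$ in the set $\cA=\{\xi\in\R^d:2N\le\tau(\xi)\le6N\}$.
\end{prop}

\subsection{Resonant frequencies}
Put $L=2\lceil N^\eta\rceil$ and $J=\lfloor N/L\rfloor$, and let $n_j=(J-j)L$ for integers $j\le J$. Thus $n_j$ decreases as $j$ increases, and $n_J=0$.

The number of defects of a frequency is not subadditive, so we use a substitute. For $\xi\in\R^d$ put
\[
t_j(\xi)=\inf_z\Bigl(\#\{n\ge n_j:(\partial z)_n\ne0\}+\sup_{n\ge n_j}\|z_n-x_n(\xi)\|\Bigr),
\]
where $z$ runs over the finitely supported sequences $[n_j,\infty)\to\Z^m$. This quantity is even and subadditive in $\xi$, nondecreasing in $j$, and zero at $\xi=0$. Taking $z=z(\xi)$, or extending a given sequence to the left by $z(\xi)$, we see from \eqref{e-def} that for $l\le j$,
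\begin{equation}\label{e-t}
t_j(\xi)\le C+C\psi_{[n_j,\infty)}(\xi),\qquad t_j(\xi)-t_l(\xi)\le C+C\psi_{[n_j,n_l)}(\xi).
\end{equation}

In the spirit of the Pliss lemma \cite{Pl72}, define the \emph{excess}
\[
s_j(\xi)=\max_{i\le j}\bigl(t_j(\xi)-t_i(\xi)-(j-i)\bigr)\ge0,
\]
where $i$ may be negative. Then $|s_j(\xi)-s_j(\xi')|\le2t_j(\xi-\xi')$. Also $s_{j+1}=\max\{0,s_j+t_{j+1}-t_j-1\}$. Summing this recursion gives, for $l\le j$,
\begin{equation}\label{e-pliss}
j-l\le s_l(\xi)+t_j(\xi)-t_l(\xi)+\#\{i\in(l,j]:s_i(\xi)=0\}.
\end{equation}

Let $0\le j<J$. We say that $\xi\in\cA$ is \emph{resonant at $j$} if
\[
s_j(\xi)=0\qquad\text{and}\qquad\psi_{[n_{j+1},n_j)}(\xi)\le1.
\]
We say that $\xi$ and $\xi'$ are \emph{close at $j$} if $\tau(\xi-\xi')<n_j-L/2$. Let $\cR_j$ be a maximal set of frequencies resonant at $j$, no two of which are close at $j$. It is finite, and every frequency resonant at $j$ is close at $j$ to one of its points.

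By Corollary~\ref{c-log}, for each fixed $W$ and all large $N$,
\begin{equation}\label{e-far}
\psi_{[n_{j+1},\infty)}(\xi-\xi')\ge W\log N\qquad\text{if $\xi,\xi'$ are not close at }j.
\end{equation}
It follows that distinct $\theta,\theta'\in\cR_j$ satisfy $\tau(\theta-\theta')\ge n_j$, since otherwise $\psi_{[n_{j+1},\infty)}(\theta-\theta')\le4+C$. In particular, no frequency is close at $j$ to two points of $\cR_j$.

\begin{lem}\label{l-sum}
For large $N$, every $0\le j<J$ and every sequence $(y_n)$ in $\R^m$,
\[
\sum_{\theta\in\cR_j}\exp\Bigl(-\frac\kappa4\sum_{n\ge n_j}\|x_n(\theta)-y_n\|^2_{\Z^m}\Bigr)\le N^C .
\]
\end{lem}

\begin{proof}
For $u\in\N$, let $\cR(u)$ be the set of $\theta\in\cR_j$ for which the inner sum is at most $u$. It suffices to show that $\#\cR(u)\le N^Ce^{\kappa u/8}$.

Fix $\theta_0\in\cR(u)$. For $\theta\in\cR(u)$ we have $\psi_{[n_j,\infty)}(\theta-\theta_0)\le4u$. So $\theta-\theta_0$ has at most $T:=Cu+\log(7N)$ defects in $[n_j,\infty)$. Put $r=\min\{T(7N)^{\eta/2},7N\}$, and take a maximal subset of $\cR(u)$ whose nonzero differences satisfy $\tau\ge n_j+r$. We apply Proposition~\ref{p-count}, with parameters $\delta$, $\eta/2$ and $7N$, to its image under $\theta\mapsto B^{n_j}(\theta-\theta_0)$. (If $r=7N$, the subset is a single point.) This covers $\cR(u)$ by at most $e^{\delta T}$ sets of the form
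\[
\{\theta\in\cR_j:\tau(\theta-\theta_*)<n_j+r\}.
\]

We bound the size of one such set. Let $i=j-\lceil r/L\rceil$. For each $\theta$ in the set, choose $z$ attaining $t_j(\theta)$ to within $1$. By \eqref{e-t}, $\sup_n\|z_n-x_n(\theta)\|\le CN$. The restriction of $z$ to $[n_i,\infty)$ competes in the definition of $t_i(\theta)$, and $s_j(\theta)=0$. So the number of defects of $z$ in $[n_j,n_i)$ is at most
\[
t_j(\theta)-t_i(\theta)+1\le j-i+1.
\]
There are at most $N^C$ choices for the position and value of each defect. There are also at most $N^C$ choices for $z[n_i]$, which lies within $CN$ of $x(\theta_*)[n_i]$. These data determine $z[n_j]$, and hence they determine $B^{n_j}\theta$ to within $CN$. The points of $B^{n_j}\cR_j$ are $1$-separated, so the set has at most $N^{C(r/L+1)}$ elements.

Since $(r/L)\log N=o(T)$, we get $\#\cR(u)\le N^Ce^{2\delta T}$. It remains to choose $\delta$ small in terms of $\Phi$ and $\kappa$.
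\end{proof}

\subsection{Creating zeros}
For $0\le l\le j\le J$, consider the entire functions
\[
G_j(\xi)=\prod_{n\ge n_j}H(B^n\xi),\qquad H_{l,j}(\xi)=\prod_{n_j\le n<n_l}H(B^n\xi).
\]
Define $F_0=G_0$ and, for $0\le j<J$,
\begin{equation}\label{e-rec}
F_{j+1}(\xi)=H_{j,j+1}(\xi)\Bigl(F_j(\xi)-\sum_{\theta\in\cR_j}F_j(\theta)\,G_j(\xi-\theta)\Bigr).
\end{equation}
For $\xi\in\cA$, put
\[
U_j(\xi)=\sup\{|F_j(\xi+\zeta)|:\zeta\in\C^d,\ \|B^{n_j}\zeta\|\le1\}.
\]

Given $j$ and $\xi\in\cA$, we call a pair $(l,\theta)$ \emph{admissible} if the following two conditions hold:
\begin{itemize}
\item either $0\le l<j$ and $\theta\in\cR_l$, or $(l,\theta)=(0,0)$;
\item $\xi$ is resonant at no index strictly between $l$ and $j$.
\end{itemize}
We use the convention $U_0(0)=1$, and we write
\[
\Psi_{l,j}(\theta,\xi)=\psi_{[n_l,\infty)}(\xi-\theta)+\psi_{[n_j,n_l)}(\xi).
\]

\begin{lem}\label{l-key}
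Fix $W>0$ and let $N$ be large. For $0\le j\le J$ and $\xi\in\cA$,
\begin{equation}\label{e-key}
U_j(\xi)\le N^{-W}\sum_{(l,\theta)\text{ admissible}}U_l(\theta)\,e^{-\kappa\Psi_{l,j}(\theta,\xi)/2}.
\end{equation}
Moreover, there is $C_1$, depending only on $\Phi$, such that every admissible pair satisfies
\begin{equation}\label{e-weight}
j+t_j(\xi)\le l+t_l(\theta)+C_1\bigl(1+\Psi_{l,j}(\theta,\xi)\bigr).
\end{equation}
\end{lem}

\begin{proof}
Let $i<j$ be the largest index at which $\xi$ is close to a point $\theta_*\in\cR_i$. If there is none, put $i=0$. In either case $\xi$ is resonant at no index in $(i,j)$. By \eqref{e-rec},
\[
F_j=H_{i,j}F_i-\sum_{l=i}^{j-1}\sum_{\theta\in\cR_l}F_l(\theta)\,G_l(\cdot-\theta)\,H_{l,j},
\]
and all pairs in this sum are admissible. We evaluate at $\xi+\zeta$, where $\|B^{n_j}\zeta\|\le1$.

First consider a term in which $\theta$ is not close to $\xi$ at $l$. By Lemma~\ref{l-prod}, its modulus is at most $CU_l(\theta)e^{-\kappa\Psi_{l,j}(\theta,\xi)}$. As $\theta$ is resonant at $l$,
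\[
\psi_{[n_{l+1},\infty)}(\xi-\theta)\le2\Psi_{l,j}(\theta,\xi)+2 .
\]
By \eqref{e-far}, $\Psi_{l,j}(\theta,\xi)$ therefore exceeds any fixed multiple of $\log N$ for large $N$. So the term obeys the bound in \eqref{e-key}.

If $\theta_*$ does not exist, the only other term is $H_{0,j}F_0=G_j$. Its modulus is at most $Ce^{-\kappa\Psi_{0,j}(0,\xi)}$. Since $\tau(\xi)\ge n_j+N$, Corollary~\ref{c-log} gives the same conclusion for this term.

If $\theta_*$ exists, what remains is $H_{i,j}\,g$, where $g=F_i-F_i(\theta_*)G_i(\cdot-\theta_*)$. We have $g(\theta_*)=0$, and $|g|\le CU_i(\theta_*)$ on the complex ball $\|B^{n_i}(\cdot-\theta_*)\|\le1$. Since $\|B^{n_i}(\xi+\zeta-\theta_*)\|\le2\rho^{L/2}$, the Schwarz lemma gives
\[
|g(\xi+\zeta)|\le C\rho^{L/2}U_i(\theta_*).
\]
Also $|H_{i,j}(\xi+\zeta)|\le C\exp(-\kappa\psi_{[n_j,n_i)}(\xi))$ and $\psi_{[n_i,\infty)}(\xi-\theta_*)\le C$. This completes the proof of \eqref{e-key}.

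Now let $(l,\theta)$ be admissible, and write $\Psi=\Psi_{l,j}(\theta,\xi)$. By \eqref{e-t}, both $t_l(\xi-\theta)$ and $t_j(\xi)-t_l(\xi)$ are at most $C(1+\Psi)$. Hence $t_j(\xi)\le t_l(\theta)+C(1+\Psi)$. As $s_l(\theta)=0$, we also get $s_l(\xi)\le C(1+\Psi)$. If $l<i'<j$ and $s_{i'}(\xi)=0$, then $\psi_{[n_{i'+1},n_{i'})}(\xi)>1$, because $\xi$ is not resonant at $i'$. So there are at most $\Psi$ such indices. Then \eqref{e-pliss} gives $j-l\le C(1+\Psi)$, and \eqref{e-weight} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-one}]
We fix $W$ much larger than the exponent in Lemma~\ref{l-sum}, and put $\gamma=\kappa/(4C_1)$. We claim that
\begin{equation}\label{e-ind}
U_j(\xi)\le e^{-\gamma(j+t_j(\xi))}\qquad(\xi\in\cA,\ 0\le j\le J).
\end{equation}
The same bound holds for the pair $(0,0)$ by convention. Assume \eqref{e-ind} for all indices below $j$. Then Lemma~\ref{l-key} gives
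\[
U_j(\xi)\le e^{-\gamma(j+t_j(\xi))}\,N^{-W}e^{\kappa/4}\sum_{(l,\theta)\text{ admissible}}e^{-\kappa\Psi_{l,j}(\theta,\xi)/4}.
\]
By Lemma~\ref{l-sum} with $y=x(\xi)$, the last sum is at most $1+N^{C+1}$. This proves \eqref{e-ind} by induction. In particular, $|F_J|\le e^{-\gamma J}$ on $\cA$.

Next we bound the total size of the corrections, $Z=\sum_{0\le j<J}\sum_{\xi\in\cR_j}U_j(\xi)$. For fixed $(l,\theta)$ we have
\[
\Psi_{l,j}(\theta,\xi)=\sum_{n\ge n_j}\|x_n(\xi)-y_n\|_{\Z^m}^2,
\]
where $y_n=x_n(\theta)$ for $n\ge n_l$ and $y_n=0$ otherwise. Summing \eqref{e-key} over $j$ and $\xi\in\cR_j$, and using Lemma~\ref{l-sum} again, we find $Z\le N^{C+1-W}(1+Z)$. As $Z$ is finite, $Z\le N^{-2}$.

Put $X_n=\sum_{i\ge n}A^ia_{\omega_i}$ and
\[
f_0=1-\sum_{j=0}^{J-1}\sum_{\theta\in\cR_j}F_j(\theta)\,e(-\langle\theta,X_{n_j}\rangle).
\]
Then $|f_0-1|\le N^{-2}$. By independence of the digits and \eqref{e-rec},
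\[
\E[f_0\,e(\langle\xi,X_0\rangle)]=F_J(\xi).
\]
Since $\cA=-\cA$, the bound $e^{-\gamma J}$ on $\cA$ remains valid with $\operatorname{Re}f_0$ in place of $f_0$. For $\xi\in\cA$, replacing $X_0$ by $X_0-X_{7N}$ changes the expectation by at most $C\rho^N$. Let $f$ be the conditional expectation of $\operatorname{Re}f_0$ given $\omega_0,\dots,\omega_{7N-1}$, divided by its mean. As $J\ge N^{1-\eta}/3$ for large $N$, this function has the required properties.
\end{proof}

\subsection{Combining the scales}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Different ranges of frequencies will be handled by disjoint sets of digits. Choose a prime $Q\ge3$ so large that distinct roots of $P$ have distinct $Q$-th powers. The derivative of $x^Q$ does not vanish at these roots, so $x^Q$ generates the algebra $\Q[x]/(P)$. Thus $A=g(A^Q)$ for some $g\in\Q[x]$.

We check that $\Phi'=\{A^Qx+a_\ell\}_{\ell=1}^m$ satisfies the same hypotheses as $\Phi$. The matrices $A$ and $A^Q$ have the same invariant subspaces, so $\Phi'$ is affinely irreducible. Likewise $B$ and $B^Q$ have the same eigenvectors. Each eigenvalue $\beta$ of $A^{-1}$ satisfies $\beta^{-1}=g(\beta^{-Q})$. So if $\beta_1,\dots,\beta_k$ are eigenvalues of $A^{-1}$ whose $Q$-th powers form a Pisot--Salem tuple, then they form such a tuple themselves. Hence both (a) and (b) pass to $\Phi'$. Let $\tau'$ denote the function $\tau$ of $\Phi'$.

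Apply Proposition~\ref{p-one} to $\Phi'$ with $N=2^i$ and $\eta=\eta_i$, where $\eta_i\to0$ sufficiently slowly. This gives functions $f_i$ for all large $i$. Let $r_i\in\{0,1,2\}$ be the residue of $i$ modulo $3$. The sets
\[
D_i=\{Qn+r_i:2^i\le n<2^{i+3}\}
\]
are disjoint, and $\#D_i=7\cdot2^i$. We evaluate $f_i$ at the digits $(\omega_n)_{n\in D_i}$, in increasing order of $n$, and put $f=\prod_{i\ge i_0}f_i$. The product converges uniformly and $\E f=1$. If $i_0$ is large, then $|f-1|\le\varepsilon$. Let $\nu$ be the law of $\sum_nA^na_{\omega_n}$ when the law of the digits is multiplied by $f$. Then $(1-\varepsilon)\mu\le\nu\le(1+\varepsilon)\mu$.

Under the new law, the digits in $D_i$ are still independent of all the other digits. So for $i\ge i_0$, $|\widehat\nu(\xi)|$ is at most the modulus of the expectation in Proposition~\ref{p-one}, taken for $\Phi'$ and $f_i$ at the frequency $\xi_i=B^{Q2^i+r_i}\xi$. Given a large $\xi$, choose $i$ with $3.2\cdot2^i\le\tau'(\xi)<6.4\cdot2^i$. Then $\tau'(\xi_i)=\tau'(\xi)-2^i+O(1)$ lies in $[2\cdot2^i,6\cdot2^i]$, and therefore
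\[
|\widehat\nu(\xi)|\le\exp\bigl(-2^{i(1-2\eta_i)}\bigr).
\]
Since $2^i$ is comparable to $\log|\xi|$, the theorem follows.
\end{proof}

\section{Proofs of Theorems \ref{t-conv} and \ref{t-line} and Corollary \ref{c-disc}}\label{s-6}

Both lower bounds come from one proposition. Let $F$ be a number field with ring of integers $\mathcal O$ and embeddings $\sigma_1,\dots,\sigma_D$. Suppose that $\{\sigma_1,\dots,\sigma_k\}$ is closed under complex conjugation. Put $\sigma=(\sigma_1,\dots,\sigma_k)$, and let $V\subset\C^k$ be the real span of $\sigma(F)$, which has dimension $k$. Products in $\C^k$ are taken coordinatewise.

\begin{prop}\label{p-low}
Let $\beta_\ell,b_\ell\in\mathcal O$ for $1\le\ell\le m$, with $|\sigma_j(\beta_\ell)|>1$ for $j\le k$ and $|\sigma_j(\beta_\ell)|\le1$ for $j>k$. Let $K\subset V$ be the attractor of the maps $\phi_\ell(x)=\sigma(\beta_\ell^{-1})x+\sigma(b_\ell)$. If $K$ has upper box dimension less than $k$, then $K$ allows only logarithmic decay.
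\end{prop}

\begin{proof}
There is $c>0$ such that for large $X$, the set $K$ is a union of at most $X^{k-c}$ compact pieces of diameter at most $1/(20kX)$. Let $N$ be large, and take $X=N^{(m+2D+1)/c}$.

For a word $w=w_1\cdots w_N$, put $\beta_w=\beta_{w_1}\cdots\beta_{w_N}$. Then
\[
\phi_{w}(x):=\phi_{w_1}\circ\dots\circ\phi_{w_N}(x)=\sigma(\beta_w^{-1})\bigl(x+\sigma(z_w)\bigr),\qquad z_w=\sum_{i=1}^N\beta_{w_i}\cdots\beta_{w_N}b_{w_i}.
\]
Here $z_w\in\mathcal O$, and $\sigma_j(z_w)=O(N)$ for $j>k$. The product $\beta_w$ takes at most $(N+1)^m$ values. So for any probability measure $\nu$ on $K$, there are a value $\beta$ and a piece $K'$ such that $Y=\bigcup_{\beta_w=\beta}\phi_w(K')$ satisfies
\[
\nu(Y)\ge a:=(N+1)^{-m}X^{c-k}.
\]

Let $\Gamma$ be the set of $\gamma\in\mathcal O$ with $|\sigma_j(\gamma)|\le X$ for $j\le k$ and $|\sigma_j(\gamma)|\le N^{-2}$ for $j>k$. By van der Corput's form of Minkowski's theorem, $\#\Gamma$ is at least a constant times $X^kN^{-2D}$. So $\#\Gamma\ge4/a$ for large $N$.

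For $\gamma\in\mathcal O$, the real linear form $\xi_\gamma(x)=\sum_{j\le k}\sigma_j(\gamma\beta)x_j$ is a frequency on $V$. Suppose that $\gamma\in\Gamma$ and $\beta_w=\beta$. The trace of $\gamma z_w$ is an integer, so
\[
\xi_\gamma(\phi_w(x))\equiv\sum_{j\le k}\sigma_j(\gamma)x_j+O(1/N)\pmod1 .
\]
Fix $y_0\in Y$. It follows that $\xi_\gamma(y-y_0)$ is within $1/8$ of an integer for all $y\in Y$ and $\gamma\in\Gamma$. Therefore
\[
\frac a2(\#\Gamma)^2\le\int\Bigl|\sum_{\gamma\in\Gamma}e(\xi_\gamma(y-y_0))\Bigr|^2d\nu(y)\le\#\Gamma+(\#\Gamma)^2\max_{\gamma\ne\gamma'}|\widehat\nu(\xi_{\gamma-\gamma'})| .
\]
So $|\widehat\nu(\xi_{\gamma-\gamma'})|\ge a/4\ge N^{-C}$ for some distinct $\gamma,\gamma'\in\Gamma$, with $C$ independent of $N$ and $\nu$. The nonzero algebraic integer $\gamma-\gamma'$ has $|\sigma_j(\gamma-\gamma')|\ge1$ for some $j$, and necessarily $j\le k$. Hence $\log|\xi_{\gamma-\gamma'}|$ is at least a positive constant times $N$. Letting $N\to\infty$ completes the proof.
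\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-conv}]
We may assume that $a_1=0$. Take $F=\Q(\beta_1)$, with $\sigma_j(\beta_1)=\beta_j$ for $j\le k$. Then
\[
\pi(Ax+a_\ell)=\sigma(\beta_1^{-1})\pi(x)+\sigma(P_\ell(\beta_1)),
\]
so Proposition~\ref{p-low} applies to $\pi(K)\subset V$. Since $K$ spans $\R^d$ and the $\zeta_j$ are linearly independent, $\pi$ maps $\R^d$ onto $V$. Its adjoint $\pi^*$ is therefore injective. The theorem follows from the identity $\widehat{\pi\nu}(\xi)=\widehat\nu(\pi^*\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-line}]
The box and Hausdorff dimensions of a self-similar set agree \cite{Fa89}. After scaling $K$ by a positive integer, the $a_\ell$ are algebraic integers. So (i) is the case $k=1$ of Proposition~\ref{p-low}.

In case (ii), there are an index $i$ and a place $v$ of $F$, other than the one given by $F\subset\R$, with $|r_i|_v<1$. Let $\Phi'$ consist of all compositions in which $\phi_i$ occurs $n$ times and every other $\phi_\ell$ occurs twice. These maps have a common ratio $r$, and we choose $n\ge2$ so large that $|r|_v<1$.

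We have $\phi_1\circ\phi_\ell-\phi_\ell\circ\phi_1=(r_1-1)a_\ell$. So the differences of translations in $\Phi'$ include $(r_1-1)a_\ell$ and $r_\ell(r_1-1)a_2$ for every $\ell$. Since $a_2=1-r_2\ne0$, the system $\Phi'$ is affinely irreducible, and the ratios of these differences generate $F$.

If $\Phi'$ were a Pisot--Salem IFS, these ratios would lie in $\Q(r)$, so that $F=\Q(r)$. Moreover $r^{-1}$ would be an algebraic integer with all its other conjugates in the closed unit disc. This contradicts $|r^{-1}|_v>1$. Hence Theorem~\ref{t-main}(a) applies to $\Phi'$, whose attractor is contained in $K$.

For $C_\lambda$, the normalized system is $\{\lambda x,\lambda x+1-\lambda\}$ and $F=\Q(\lambda)$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-disc}]
Let $\nu$ be given by Theorem~\ref{t-main}. Write $D_N(x)$ for the discrepancy, and put $\delta_N=\exp(-(\log N)^{1-\eta})$. Only $O(N^{3/2})$ pairs $n,n'\le N$ satisfy $|q_n-q_{n'}|\le N^{1/(2d)}$. Hence, uniformly in $h\in\N$,
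\[
\int\Bigl|\frac1N\sum_{n\le N}e(h\langle q_n,x\rangle)\Bigr|^2d\nu(x)=O(\delta_N^8).
\]
The Erd\H{o}s--Tur\'an inequality gives $\int D_N\,d\nu=O(\delta_N^4\log N)$, so $\nu\{D_N>\delta_N\}=O(\delta_N^3\log N)$.

Define $N_1=2$ and $N_{i+1}=\lceil(1+\delta_{N_i})N_i\rceil$. Each range $[N,2N]$ contains $O(1/\delta_N)$ terms of this sequence. By the Borel--Cantelli lemma, for $\nu$-a.e.\ $x$ we have $D_{N_i}(x)\le\delta_{N_i}$ for all large $i$. For $N_i\le N<N_{i+1}$, we have $D_N\le D_{N_i}+O(\delta_N)$. Since $\mu$ and $\nu$ are equivalent, the corollary follows on letting $\eta$ run through a sequence tending to $0$.
\end{proof}

\section{Examples}\label{s-7}

\begin{exmp}
Three Cantor sets show the three possible behaviours. The set $C_{1/3}$ carries no Rajchman measure. If $\beta\approx2.297$ is the Salem root of $x^4-2x^3-2x+1$, then $C_{1/\beta}$ carries a Rajchman measure but allows only logarithmic decay. The set $C_{2/5}$ carries a measure with almost power Fourier decay that is comparable to the Hausdorff measure on it.
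\end{exmp}

\begin{exmp}
Let $K\subset\R$ be a self-similar set with rational parameters and dimension in $(0,1)$. By Theorem~\ref{t-line}, $K$ carries a measure with almost power Fourier decay exactly when some contraction ratio is not the reciprocal of an integer. Irrational translations can change the answer: $\{x/10,\ x/10+1,\ x/10+\sqrt2\}$ is not a Pisot--Salem IFS, so Theorem~\ref{t-main}(a) applies to it.
\end{exmp}

\begin{exmp}
Suppose that $A$ has rational entries and that no eigenvalue of $A^{-1}$ is an algebraic integer. Then Theorem~\ref{t-main}(b) applies for all real translations that make the system affinely irreducible. One such matrix is the Jordan block
\[
A=\begin{pmatrix}2/5&1\\0&2/5\end{pmatrix}.
\]
\end{exmp}

\end{document}
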